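\documentclass[letterpaper,leqno,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,esint}
\usepackage[margin=1.0in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Om}{\Omega}
\newcommand{\ud}{\,\mathrm d}
\newcommand{\nm}[1]{\lVert#1\rVert}
\newcommand{\ip}[1]{\langle#1\rangle}
\newcommand{\pk}{\mathbf P}
\newcommand{\Le}{\mathscr L_\e}
\newcommand{\J}{\mathcal J}
\newcommand{\E}{\mathcal E}
\newcommand{\Kc}{\mathcal K}
\newcommand{\Oc}{\mathcal O}
\newcommand{\Vc}{\mathcal V}
\newcommand{\Ac}{\mathcal A}
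\newcommand{\Nc}{\mathcal N}
\newcommand{\Rc}{\mathcal R}
\newcommand{\Sc}{\mathcal S}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\newcommand{\gn}{|g|_{\infty,-}}
\newcommand{\step}[1]{\par\smallskip\noindent\underline{#1}.\ }
\newcommand{\topic}[1]{\par\smallskip\noindent\emph{#1}.\ }
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator*{\esssup}{ess\,sup}

\title[The Boltzmann Equation in Lipschitz Domains]{Wedge Layers and Hydrodynamic Limit of the Steady Boltzmann Equation in Lipschitz Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the steady hard-sphere Boltzmann equation in an arbitrary bounded Lipschitz domain in two or three dimensions. The boundary condition is any measurable combination of in-flow and diffuse reflection, and the data are only assumed bounded. We prove that the linearized problem obeys a maximum principle whose constant is independent of the Knudsen number. From it we obtain existence and uniqueness of the Boltzmann layer in every Lipschitz cone, including all convex and reentrant wedges. We then construct nonnegative solutions of the nonlinear equation and prove that they converge to the Navier--Stokes--Fourier system, with the Milne end states as nontangential boundary values. The data may have any size under Leray's flux condition. In polygons and polyhedra, the fluid solution and the side, wedge and vertex layers approximate the Boltzmann solution in $L^\infty$ up to the boundary. The rate is algebraic when the limiting flow is nondegenerate.
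\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The standard test problems of rarefied gas dynamics have corners. Examples are the driven cavity, the flow over a step, and a channel with an inlet and an outlet. In these problems the boundary data, and often the type of the boundary condition, jump along the edges. The mathematical theory of the steady hydrodynamic limit, on the other hand, has been developed for smooth containers.

Ouyang and Wu \cite{OW26} recently treated corners for the one-speed neutron transport equation. They constructed a kinetic wedge layer and proved an $L^\infty$ diffusion approximation in convex polygons. Their argument rests on the comparison principle of that scalar model. Here we solve the corresponding problem for the nonlinear Boltzmann equation, whose linearization has no comparison principle. We allow reentrant corners, three-dimensional vertices and incompatible data, and we prove the limit itself in every Lipschitz domain.

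\subsection{Problem Setup}

The domain $\Om$ is connected. It is either a bounded Lipschitz domain in $\R^3$, or a product $\Om'\times(\R/\mathbb Z)$ with a bounded Lipschitz domain $\Om'\subset\R^2$. The second case contains the planar problems. Let $n$ be the outward normal, $\sigma$ the surface measure, and $\gamma_\pm:=\{(x,v)\in\partial\Om\times\R^3:\pm v\cdot n>0\}$. Integrals over $\gamma_\pm$ are taken with respect to $|v\cdot n|\ud\sigma\ud v$.

Fix a measurable function $\iota\colon\partial\Om\to\{0,1\}$. We prescribe the in-flow where $\iota=0$ and impose diffuse reflection where $\iota=1$. Let $Q$ be the hard-sphere collision operator and $\mu(v):=(2\pi)^{-3/2}e^{-|v|^2/2}$. For Knudsen number $\e>0$, the problem is
\begin{align}
 v\cdot\nabla_xF^\e&=\e^{-1}Q(F^\e,F^\e)\quad\text{in }\Om\times\R^3,\label{eq:B}\\
 F^\e\big|_{\gamma_-}&=(\mu+\e\sqrt\mu\,g^\e)\Big(1-\iota+\iota\sqrt{2\pi}\int_{v'\cdot n>0}F^\e\,(v'\cdot n)\ud v'\Big).\label{eq:BC}
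\end{align}
We call the container \emph{closed} if $\iota=1$ almost everywhere, and \emph{open} otherwise. In a closed container we add the normalization $\iint|v|^2F^\e\ud x\ud v=3|\Om|$.

Write $F^\e=\mu+\e\sqrt\mu f^\e$, and set
\begin{gather*}
 \Gamma(f,h):=\frac{Q(\sqrt\mu f,\sqrt\mu h)+Q(\sqrt\mu h,\sqrt\mu f)}{2\sqrt\mu},\qquad Lf:=-2\Gamma(\sqrt\mu,f)=\nu f-Kf,\\
 \Le:=v\cdot\nabla_x+\e^{-1}L,\qquad \J f:=\sqrt{2\pi}\int_{v\cdot n>0}f\sqrt\mu\,(v\cdot n)\ud v,
\end{gather*}
where $\nu(v)\simeq1+|v|$ is the collision frequency. Then \eqref{eq:B}--\eqref{eq:BC} read
\begin{align}
 \Le f^\e=\Gamma(f^\e,f^\e),\qquad f^\e\big|_{\gamma_-}=\iota\sqrt\mu\,\J f^\e+g^\e(1+\e\iota\J f^\e).\label{eq:NL}
\end{align}
The associated linear problem is
\begin{align}
 \Le f=S,\qquad f\big|_{\gamma_-}=\iota\sqrt\mu\,\J f+g.\label{eq:L}
\end{align}

Let $w(v):=e^{|v|^2/5}$. We denote the inner product of $L^2(\R^3_v)$ by $\ip{\cdot,\cdot}$ and use the norms
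\begin{gather*}
 |f|_q:=\nm f_{L^q_v},\qquad |f|_\nu:=|\nu^{1/2}f|_2,\qquad |f|_w:=|wf|_\infty,\\
 \nm f_{\infty,\Oc}:=\esssup_{x\in\Oc}|f(x)|_w,\qquad \nm f_{2,\Oc}^2:=\int_\Oc|f|_\nu^2\ud x,\qquad \gn:=\esssup_{\gamma_-}w|g|.
\end{gather*}
The set $\Oc$ is omitted when it is the whole domain. A \emph{solution} is a distributional solution with $\nm f_\infty<\infty$. Its traces are defined in Section~\ref{sec:transport}. Sources always satisfy $\nm{\nu^{-1}S}_\infty<\infty$. Boundary data are always \emph{admissible}, which means that
\begin{align}
 \gn<\infty,\qquad \iota(x)\int_{v\cdot n<0}g\sqrt\mu\,(v\cdot n)\ud v=0\quad\text{for almost every boundary point }x.\label{eq:adm}
\end{align}
The second condition says that no mass crosses a reflecting wall.

\subsection{Literature and Main Contributions}

\topic{Neutron transport}
Wu and Guo \cite{WG15} showed that the classical boundary layer expansion fails in $L^\infty$ on a curved boundary, and introduced a geometric correction. Guo and Wu \cite{GW23} proved the $L^2$ limit in smooth nonconvex domains. The work closest to ours is \cite{OW26}. It gives wedge layers and an algebraic $L^\infty$ rate in convex polygons, for sidewise smooth data whose Milne end states agree at the vertices. It also gives an $L^2$ rate in general polygons.

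\topic{The steady Boltzmann equation}
Esposito, Guo, Kim and Marra \cite{EGKM} derived the steady Navier--Stokes--Fourier system in $C^3$ domains, for diffuse reflection with a small Lipschitz wall temperature. Their $L^2$--$L^6$--$L^\infty$ method bounds $\e^{1/2}\nm{f}_\infty$. Wu and Ouyang \cite{WO20} obtained an $L^\infty$ expansion in smooth convex domains with diffuse reflection. Ouyang and Wu \cite{OW23} proved the $L^2$ limit for in-flow data in smooth, possibly nonconvex domains. Medina \cite{Med} constructed steady states in $C^2$ domains and in a circular cylinder, for Maxwell boundary conditions and bounded wall temperatures of oscillation $O(\e^{12})$. We know of no earlier hydrodynamic limit for \eqref{eq:B} in a domain with edges.

\topic{Kinetic layers}
The linearized half-space problem was solved in \cite{BCN,CGS}. Flows near edges have been studied formally and numerically, see \cite{Sone,TA}. We know of no earlier well-posedness result for the linearized Boltzmann equation in a wedge.

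\topic{Elliptic theory}
The $L^2$ Dirichlet problem for the Stokes system in Lipschitz domains was solved by Fabes, Kenig and Verchota \cite{FKV}. Shen \cite{Shen95} proved the maximum principle for this system in dimension three, following the method of Dahlberg and Kenig \cite{DK}. Our iteration over scales is modeled on large-scale regularity theory in homogenization \cite{AL,AS}, and especially on its version for Lipschitz domains in \cite{Shen17}.

\topic{Main contributions}
\begin{enumerate}[label=\textup{(\arabic*)},leftmargin=*]
\item \emph{Uniform maximum principle.} Theorem~\ref{thm:max} bounds the solution of \eqref{eq:L} by its boundary data in $L^\infty$, without loss in $\e$, in every Lipschitz domain.
\item \emph{Boltzmann layers in cones.} Theorem~\ref{thm:cone} classifies the bounded solutions in a Lipschitz cone. For given boundary data there is exactly one free parameter, the pressure at infinity.
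\item \emph{Hydrodynamic limit in Lipschitz domains.} Theorem~\ref{thm:main} gives nonnegative solutions of \eqref{eq:B}--\eqref{eq:BC} and identifies their limit for bounded measurable data.
\item \emph{Approximation up to edges and vertices.} Theorem~\ref{thm:poly} gives the $L^\infty$ approximation in polygons and Lipschitz polyhedra. Neither convexity nor compatibility of the data is assumed.
\end{enumerate}

\subsection{Notation and Coordinate Systems}

The constants $C,c>0$ do not depend on $\e$. Pointwise estimates hold almost everywhere. We write $d(x)$ for the distance to the boundary.

\topic{Fluid variables}
For $p\in\R$ and $U=(u,\theta)\in\R^3\times\R$, put
\[
 \Pi(p,U):=\Big(p+u\cdot v+\theta\,\frac{|v|^2-5}2\Big)\sqrt\mu,\qquad \chi:=\frac{|v|^2}3\sqrt\mu .
\]
The functions $\Pi(p,U)$ form $\ker L$. Let $\pk$ be the orthogonal projection onto $\ker L$ and $f^\perp:=f-\pk f$. The pressure, velocity and temperature of $f$ are defined by $\pk f=\Pi(p,U)$. Thus $p=\ip{f,\chi}$. We write $p_\Oc:=\fint_\Oc p$. A \emph{Stokes--Fourier field} is a smooth $H=(H_u,H_\theta)$ such that $\dv H_u=0$, $\Delta H_u$ is a gradient, and $\Delta H_\theta=0$.

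For a source $S$, let $m_0:=\ip{S,\sqrt\mu}$, $m_i:=\ip{S,v_i\sqrt\mu}$ for $i=1,2,3$, and $m_4:=\ip{S,\frac12(|v|^2-5)\sqrt\mu}$. Set
\begin{align}
 [S]:=\esssup_x\Big(|S|_2+\e^{-1}\sum_{i=1}^4|m_i|\Big),\qquad [S]_*:=[S]+\e\nm{\nu^{-1}S}_\infty.\label{eq:Snorm}
\end{align}
The source $\chi$ has $m_0=1$ and $m_1=\dots=m_4=0$. Hence $[\chi]_*\le C$.

\topic{Boundary charts}
There are $M\ge1$ and $r_0\in(0,1]$ with the following property. After a rigid motion that takes a given $y\in\partial\Om$ to the origin, $\Om$ agrees in $B_{10Mr_0}$ with $\{x_3>\varphi(x')\}$, where $\varphi$ is $M$-Lipschitz. Put
\begin{gather*}
 \ell(x):=x_3-\varphi(x'),\qquad D_r=D_r(y):=\{|x'|<r,\ 0<\ell<r\},\qquad \Delta_r:=\{|x'|<r,\ \ell=0\},\\
 \Vc:=\{v:\ v_3>2M|v'|,\ 1<|v|<2\}.
\end{gather*}
The sets $r^{-1}D_r$ are Lipschitz domains with connected boundary, and $M$ controls their Lipschitz character. If $v\in\Vc$, then $-v\cdot n\ge c$, and $\ell$ increases at a rate at least $c$ along the direction $v$.

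A \emph{Lipschitz cone} is, up to rotation, a set $\Kc=\{x_3>\varphi(x')\}$ with $\varphi$ Lipschitz and positively homogeneous of degree one. Half-spaces and wedges of any opening in $(0,2\pi)$ are examples.

\topic{Rescaling}
For $r\le1$, the substitution $x=r\tilde x$ preserves the form of \eqref{eq:L}. It replaces $\e$ by $\e/r$, and it replaces $[S]$ by a number not larger than $r[S]$.

\subsection{Main Difficulties and Methods}

\topic{Absence of an expansion}
On a Lipschitz boundary the normal is only measurable. The same is true of the Milne end states, even when $g$ is smooth. The limiting flow has infinite Dirichlet energy in general, and a boundary layer ansatz cannot be differentiated. We therefore estimate the solution itself and construct no expansion. The moment equations show that $U$ differs from an exact Stokes--Fourier field by a singular integral of $f^\perp$. Integration along the directions in $\Vc$ bounds $U$ in a boundary strip of width $\e$ by the dissipation $\e^{-1}\nm{f^\perp}_2^2$. The singular integral obeys the same bound in that strip. This is the information needed to apply the $L^2$ Dirichlet theory for the Stokes system.

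\topic{The pressure}
A solution with zero in-flow on a part of the boundary need not be small near that part. A constant pressure drives condensation at the wall, with a velocity proportional to the rough field $n$. Thus boundary H\"older decay is false in its usual form. We prove decay up to the local mean pressure. We also show that this mean changes only by $O((\e/r)^{1/2})$ between the scales $r$ and $r/2$. These changes are summable, so the iteration can be continued down to the mean free path.

\topic{Layers and nonlinearity}
The same iteration gives a Liouville theorem in cones. It identifies the blow-up of the solution at almost every point of a Lipschitz boundary, and its quantitative form gives the matching in a polyhedron. The source $\Gamma(f,f)$ creates no layer at leading order. The nonlinear problem is therefore a small perturbation of a compact fixed point problem for the fluid variables.

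\subsection{Main Results}

\subsubsection{Linear theory}

\begin{theorem}[Uniform maximum principle]\label{thm:max}
There are $\e_0,C>0$, depending only on $\Om$ and $\iota$, such that for $0<\e\le\e_0$ the problem \eqref{eq:L} has a unique solution, and
\begin{align}
 \nm f_\infty\le C\big(\gn+\nm{\nu^{-1}S}_\infty+\e^{-1}\nm{\pk S}_\infty\big).\label{eq:max}
\end{align}
In a closed container we assume $\int_\Om m_0=0$ and normalize $f$ by $p_\Om=0$.
\end{theorem}

The layer equation in a Lipschitz cone $\Kc$ is
\begin{align}
 v\cdot\nabla_Y\Phi+L\Phi=0\quad\text{in }\Kc\times\R^3,\qquad \Phi\big|_{\gamma_-}=\iota\sqrt\mu\,\J\Phi+g.\label{eq:cone}
\end{align}
We say that $\Phi$ has \emph{pressure $p_\infty$ at infinity} if $\fint_{\Kc\cap B_R}|p-p_\infty|^2\to0$ as $R\to\infty$.

\begin{theorem}[Wedge and vertex layers]\label{thm:cone}
Let $\Kc$ be a Lipschitz cone, let $\iota\colon\partial\Kc\to\{0,1\}$ be measurable, and let $g$ be admissible.
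\begin{enumerate}[label=\textup{(\arabic*)},leftmargin=*]
\item Every solution of \eqref{eq:cone} has a pressure at infinity. For each $p_\infty\in\R$ there is exactly one solution with this pressure, and $\nm\Phi_\infty\le C_\Kc(\gn+|p_\infty|)$.
\item Suppose that $\Kc$ is a half-space and that $\iota,g$ are independent of $Y$. Then $\Phi$ depends only on $z=d(Y)$ and $v$. There is an end state $\E=(\E_u,\E_\theta)$ such that
\begin{align}
 |\Phi(z)-\Pi(p_\infty,\E)|_w\le C(1+z)^{-1/2}(\gn+|p_\infty|).\label{eq:milne}
\end{align}
If $\iota=1$, then $\E_u\cdot n=0$. With universal constants $c_*>0$ and $c_{**}\in\R$,
\begin{align}
 \E=\E\big|_{p_\infty=0}+p_\infty(1-\iota)(c_*n,c_{**}).\label{eq:affine}
\end{align}
\item Suppose that $\partial\Kc$ consists of finitely many flat faces, on each of which $\iota,g$ are independent of $Y$. Then there is a bounded Stokes--Fourier field $H$ in $\Kc$, homogeneous of degree zero, whose value on each face is the end state of that face. For some $q>0$,
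\[
 |\Phi(Y)-\Pi(p_\infty,H(Y))|_w\le C(1+d(Y))^{-q}(\gn+|p_\infty|).
\]
\end{enumerate}
\end{theorem}

Part (2) is a form of the classical Milne theory \cite{BCN}, in which the decay is exponential. We include a short proof because we parametrize the solutions by the pressure.

\subsubsection{Data assumptions and notation}

\begin{assumption}\label{ass:data}
The functions $g^\e$ and $g$ are admissible, $|g^\e-g|_{\infty,-}\le C\e$, and $\mu+\e\sqrt\mu\,g^\e\ge0$.
\end{assumption}

For almost every $y\in\partial\Om$, let $\E(y;p)$ be the end state for the tangent half-space at $y$, the data $\iota(y),g(y,\cdot)$, and the pressure $p$. Its measurability in $y$ is shown in the proof of Proposition~\ref{prop:linlimit}. In a closed container set $p^0:=0$. In an open container, \eqref{eq:affine} shows that exactly one number $p^0$ satisfies
\begin{align}
 \int_{\partial\Om}\E_u(y;p^0)\cdot n\ud\sigma=0.\label{eq:p0}
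\end{align}
With the viscosity $\kappa_1$ and the conductivity $\kappa_2$ from \eqref{eq:kappa}, the limit problem is
\begin{align}
 \begin{gathered}
 \dv(u\otimes u)+\nabla\pi=\kappa_1\Delta u,\qquad \dv u=0,\qquad \dv(u\theta)=\kappa_2\Delta\theta\qquad\text{in }\Om,\\
 (u,\theta)(x)\to\E(y;p^0)\quad\text{as }x\to y\text{ nontangentially, for almost every }y\in\partial\Om.
 \end{gathered}\label{eq:NSF}
\end{align}
A bounded solution is \emph{nondegenerate} if the linearization of the differential equations at this solution has no nonzero solution in $H^1_0(\Om)$.

\begin{assumption}\label{ass:poly}
The Lipschitz domain $\Om$ is a polyhedron, or $\Om'$ is a polygon. On each face, $\iota$ is constant and $|g(x)-g(\tilde x)|_w\le C|x-\tilde x|$. Adjacent faces may be coplanar.
\end{assumption}

Under Assumption~\ref{ass:poly}, let $Z_0$ be the set of vertices, $Z_1$ the union of the closed edges, and $Z_2:=\partial\Om$. In the product case $Z_0$ is empty. For $y\in\partial\Om$, let $\Phi_y^p$ be the layer with pressure $p$ in the tangent cone at $y$. Its data on each face of the cone are the limits at $y$ of $\iota$ and $g$ along the corresponding face of $\Om$. This is a vertex layer, a wedge layer or a side layer, according to the position of $y$.

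Let $b>0$ be the constant fixed in Section~\ref{sec:matching}. It depends only on $M$. Set $\delta_0:=\e^{b/4}$, $\delta_1:=\e^{b/2}$ and $\delta_2:=\e^b$. If $\dist(x,Z_k)<\delta_k$ for some $k$, take the smallest such $k$ and let $y(x)$ be a point of $Z_k$ nearest to $x$. Given a solution $U$ of \eqref{eq:NSF}, define
\begin{align}
 f^\e_{\rm app}(x):=\begin{cases}\Phi^{p^0}_{y(x)}\big(\frac{x-y(x)}\e\big),&\text{if $y(x)$ is defined},\\ \Pi(p^0,U(x)),&\text{otherwise}.\end{cases}\label{eq:app}
\end{align}

\subsubsection{Main theorems}

\begin{theorem}[Hydrodynamic limit in Lipschitz domains]\label{thm:main}
Suppose that Assumption~\ref{ass:data} holds.
\begin{enumerate}[label=\textup{(\arabic*)},leftmargin=*]
\item \emph{Small data.} There are $\eta_0,\varrho_0>0$, depending only on $\Om$ and $\iota$, with the following property. If $\gn\le\eta_0$ and $\e$ is small, then \eqref{eq:B}--\eqref{eq:BC} has exactly one solution $F^\e\ge0$ with $\nm{f^\e}_\infty\le\varrho_0$.
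\item \emph{Large data.} Let $g$ have any size, and suppose that
\begin{align}
 \E_u(\cdot\,;p^0)\cdot n\ \text{ has integral zero over each connected component of }\partial\Om.\label{eq:flux}
\end{align}
Then for all small $\e$ there is a solution $F^\e\ge0$ with $\nm{f^\e}_\infty\le C$.
\item \emph{The limit.} Every sequence of solutions with $\e\to0$ and $\nm{f^\e}_\infty\le C$ has a subsequence such that
\[
 \nm{f^\e-\Pi(p^0,U)}_{\infty,\Oc}\to0\quad\text{for every }\Oc\Subset\Om,
\]
where $U$ is a bounded solution of \eqref{eq:NSF}. For the solutions in \textup{(1)}, the whole family converges.
\end{enumerate}
\end{theorem}

\begin{theorem}[$L^\infty$ approximation in polygons and polyhedra]\label{thm:poly}
Suppose that Assumptions~\ref{ass:data} and \ref{ass:poly} hold, and let $f^\e$ converge as in Theorem~\ref{thm:main}\textup{(3)}. Then $\nm{f^\e-f^\e_{\rm app}}_\infty\to0$. For the solutions in Theorem~\ref{thm:main}\textup{(1)}, and whenever $U$ is nondegenerate,
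\begin{align}
 \nm{f^\e-f^\e_{\rm app}}_\infty\le C\e^q,\label{eq:rate}
\end{align}
where $q>0$ depends only on $M$.
\end{theorem}

\begin{remark}
Condition \eqref{eq:flux} is automatic when $\{\iota=0\}$ lies in one component of $\partial\Om$. In particular, it holds in every closed container and whenever $\partial\Om$ is connected.
\end{remark}

\begin{remark}
Let a reflecting wall have tangential velocity $\e u_{\rm w}$ and temperature $T=1+\e\theta_{\rm w}$, with $u_{\rm w},\theta_{\rm w}\in L^\infty(\partial\Om)$. Then $\mu+\e\sqrt\mu g^\e=(2\pi)^{-3/2}T^{-2}e^{-|v-\e u_{\rm w}|^2/(2T)}$, and Assumption~\ref{ass:data} holds with $g=(u_{\rm w}\cdot v+\frac12\theta_{\rm w}(|v|^2-4))\sqrt\mu$. The half-space solution is the constant $\Pi(p,(u_{\rm w},\theta_{\rm w}))$, so \eqref{eq:NSF} has the no-slip condition. Thus both theorems apply to the lid-driven cavity at every Reynolds number.
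\end{remark}

\begin{remark}
The exponent $q$ produced by the proof is small, and we do not claim that it is optimal. No rate is asserted in Theorem~\ref{thm:main}, where the data are only measurable.
\end{remark}

\subsection{Organization of the Paper}

Sections~\ref{sec:transport} and \ref{sec:elliptic} contain the kinetic and the elliptic estimates at a single scale. Section~\ref{sec:stability} combines them and proves Theorem~\ref{thm:max}. Section~\ref{sec:layers} constructs the layers. Sections~\ref{sec:linear} and \ref{sec:nonlinear} prove the linear and the nonlinear limit. Section~\ref{sec:matching} proves Theorem~\ref{thm:poly} and Theorem~\ref{thm:cone}(3).

\section{Transport Estimates and Fluid Moments}\label{sec:transport}

\subsection{Collision Operator and Energy Inequality}

We use the following standard facts for hard spheres \cite{CIP,Guo10}. The operator $L$ is self-adjoint and commutes with orthogonal transformations of $v$. Moreover $\pk\Gamma=0$, and for $0<\beta<\frac14$,
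\begin{gather}
 \ip{Lf,f}\ge c|f^\perp|_\nu^2,\qquad |Kf|_2+|Kf|_\infty\le C|f|_2,\qquad |\nu Kf|_w\le C|f|_w,\label{eq:K}\\
 |\nu^{-1}e^{\beta|v|^2}\Gamma(f,h)|_\infty\le C|e^{\beta|v|^2}f|_\infty|e^{\beta|v|^2}h|_\infty.\label{eq:Gamma}
\end{gather}
Separating large and bounded $|v|$ in \eqref{eq:K}, and using $|f|_2^2\le|f|_w|f|_1$, we obtain
\begin{align}
 |Kf|_w\le\tau|f|_w+C_\tau|f|_j\qquad(\tau>0,\ j=1,2).\label{eq:Kint}
\end{align}

Let $\sA_{ij}:=(v_iv_j-\frac13|v|^2\delta_{ij})\sqrt\mu$ and $\sB_i:=\frac12(|v|^2-5)v_i\sqrt\mu$. Let $\hat\sA,\hat\sB\in(\ker L)^\perp$ be their preimages under $L$. Since $\nu\hat\sA=\sA+K\hat\sA$, we have $\nu\hat\sA\in L^2_v$, and likewise $\nu\hat\sB\in L^2_v$. By symmetry there are $\kappa_1,\kappa_2>0$ such that
\begin{align}
 \ip{\hat\sA_{ij},\sA_{kl}}=\kappa_1\big(\delta_{ik}\delta_{jl}+\delta_{il}\delta_{jk}-\tfrac23\delta_{ij}\delta_{kl}\big),\qquad\ip{\hat\sB_i,\sB_j}=\tfrac52\kappa_2\delta_{ij}.\label{eq:kappa}
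\end{align}
For $f=\Pi(p,U)$ one has $\Gamma(f,f)=\frac12L(f^2/\sqrt\mu)$, see \cite{BGL}. Gaussian integration then gives
\begin{align}
 \ip{\hat\sA,\Gamma(f,f)}=u\otimes u-\tfrac13|u|^2I,\qquad\ip{\hat\sB,\Gamma(f,f)}=\tfrac52\theta u.\label{eq:conv}
\end{align}

Fix $v\ne0$. By the area formula, almost every line parallel to $v$ meets a Lipschitz boundary transversally in a locally finite set, and $(y,t)\mapsto y+tv$ has Jacobian $|v\cdot n(y)|$. A solution is Lipschitz on almost every chord. Its endpoint values define traces on $\gamma_\pm$ that satisfy $w|f|\le\nm f_\infty$, and integration along chords gives Green's formula. Green's formula also shows that the traces converge weakly-$*$ along a bounded, weakly-$*$ convergent sequence of solutions with bounded sources. Hence the boundary condition passes to such limits.

Let $\eta(x)\ge0$ be a Lipschitz function with compact support, on which \eqref{eq:L} holds. It need not vanish on the boundary. By \eqref{eq:adm}, the two terms of the incoming trace are orthogonal. Testing with $\eta f$ therefore gives
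\begin{align}
 \frac c\e\int\eta|f^\perp|_\nu^2+\frac12\int_{\gamma_+}\eta\,(f-\iota\sqrt\mu\J f)^2\le\frac12\int_{\gamma_-}\eta g^2+\int\eta\ip{S,f}+\frac12\int\nabla\eta\cdot\ip{vf,f}.\label{eq:energy}
\end{align}
Since $\ip{v\pk f,\pk f}=2pu$, the flux satisfies
\begin{align}
 |\ip{vf,f}|\le C|f|_\nu^2,\qquad|\ip{vf,f}-2pu|\le C|f^\perp|_\nu|f|_\nu.\label{eq:fluxid}
\end{align}

\subsection{Estimate at the Scale of the Mean Free Path}

The next lemma is a version of Guo's $L^2$--$L^\infty$ argument \cite{Guo10}. Put $\mathcal M_\e f:=\sup_{x\in\Oc}\e^{-3/2}\nm f_{2,\Oc\cap B_\e(x)}$.

\begin{lemma}\label{lem:micro}
Let $\Oc$ be $\Om$ with $\e\le cr_0$, or a Lipschitz cone, or $\R^3$. Let $a\ge0$ and $0\le s\le1$. Suppose that $f$ solves
\begin{align}
 \e v\cdot\nabla_xf+(\nu+a)f=sKf+\e S,\qquad f\big|_{\gamma_-}=\iota\sqrt\mu\J f+g.\label{eq:damped}
\end{align}
Then $\nm f_\infty\le C(\gn+\e\nm{\nu^{-1}S}_\infty+\mathcal M_\e f)$, where $C$ depends only on $M$.
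\end{lemma}

\begin{proof}
Rescale so that $\e=1$, and lift a product domain to $\R^3$. Put
\[
 G:=\gn+\nm{\nu^{-1}S}_\infty,\qquad I:=\sup_{x}\int_\Oc|x-z|^{-2}e^{-c|x-z|}|Kf(z)|_w\ud z.
\]
Let $t_b\in(0,\infty]$ be the backward exit time. In $\Oc\times\R^3$ and on $\gamma_+$,
\begin{align}
 |f(x,v)|\le e^{-\nu t_b}\sqrt\mu\,\nm{\J f}_{L^\infty}+Gw^{-1}+\int_0^{t_b}e^{-\nu t}|Kf(x-tv,v)|\ud t.\label{eq:duh}
\end{align}
Since $\nu\ge c|v|$, polar coordinates in $v$ show that the $v$-integral of the last term is at most $CI$. At a boundary point, every $v\in-\Vc$ has $v\cdot n\ge c$ and $t_b\ge1$. Hence
\begin{align}
 \sqrt{2\pi}\int_{v\cdot n>0}e^{-\nu t_b}\mu\,(v\cdot n)\ud v\le1-c.\label{eq:escape}
\end{align}
Applying $\J$ to \eqref{eq:duh} gives $\nm{\J f}_{L^\infty}\le C(G+I)$. Then \eqref{eq:duh} yields
\[
 \esssup_x|f(x)|_1\le C(G+I),\qquad\nm f_\infty\le C(G+I+\nm{Kf}_\infty).
\]
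By \eqref{eq:Kint} with $j=1$, it follows that $\nm f_\infty\le C(G+I)$. Finally, split the integral in $I$ at $|x-z|=\tau$, and use \eqref{eq:Kint} with $j=2$ on the outer part. This gives $I\le C\tau\nm f_\infty+C_\tau\mathcal M_1f$. Choose $\tau$ small.
\end{proof}

\begin{lemma}\label{lem:damped}
For $a>0$, $s=1$ and $\e\le cr_0$, the problem \eqref{eq:damped} has a solution in $\Om$.
\end{lemma}

\begin{proof}
For $s=0$, integration along characteristics reduces the problem to an affine equation for $\J f\in L^\infty(\partial\Om)$. It is a contraction by \eqref{eq:escape}. For general $s$, the operator $\nu-sK=(1-s)\nu+sL$ is nonnegative. The energy identity therefore bounds $f$ in $L^2(\Om\times\R^3)$, and then in $\nm\cdot_2$, since $K$ is bounded. Lemma~\ref{lem:micro} gives $\nm f_\infty\le C_{a,\e}(\gn+\nm{\nu^{-1}S}_\infty)$, uniformly in $s$. The method of continuity reaches $s=1$.
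\end{proof}

\subsection{The Fluid Part}

Suppose that $\Le f=S$. With summation over repeated indices, the conservation laws are
\begin{align}
 \dv u=m_0,\qquad\partial_ip+\partial_j\ip{\sA_{ij},f^\perp}=m_i,\qquad\partial_j\ip{\sB_j,f^\perp}=m_4.\label{eq:cons}
\end{align}
Pairing the equation with $\hat\sA$ and $\hat\sB$ gives
\begin{align*}
 \e^{-1}\ip{\sA_{ij},f^\perp}&=\ip{\hat\sA_{ij},S}-\kappa_1\big(\partial_iu_j+\partial_ju_i-\tfrac23\delta_{ij}m_0\big)-\partial_k\ip{v_k\hat\sA_{ij},f^\perp},\\
 \e^{-1}\ip{\sB_j,f^\perp}&=\ip{\hat\sB_j,S}-\tfrac52\kappa_2\partial_j\theta-\partial_k\ip{v_k\hat\sB_j,f^\perp}.
\end{align*}
Substituting into \eqref{eq:cons}, we obtain in distributions
\begin{align}
 \begin{aligned}
 -\kappa_1\Delta u_i+\partial_i\big(\e^{-1}p-\tfrac{\kappa_1}3m_0\big)&=\e^{-1}m_i-\partial_j\ip{\hat\sA_{ij},S}+\partial_j\partial_k\ip{v_k\hat\sA_{ij},f^\perp},\\
 -\tfrac52\kappa_2\Delta\theta&=\e^{-1}m_4-\partial_j\ip{\hat\sB_j,S}+\partial_j\partial_k\ip{v_k\hat\sB_j,f^\perp}.
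 \end{aligned}\label{eq:moments}
\end{align}

\begin{lemma}\label{lem:fluid}
Let $\Oc$ be $\Om$, or a ball or a box $D_r$ of radius comparable to one. Suppose that $\Le f=S$ in $\Oc$. Then $U=H+W+V$, where $H$ is a Stokes--Fourier field in $\Oc$ and
\[
 \nm W_{L^2(\Oc)}\le C\nm{f^\perp}_{2,\Oc},\qquad\nm V_{L^\infty(\Oc)}\le C[S].
\]
Moreover, $\nm{p-p_\Oc}_{L^2(\Oc)}\le C(\nm{f^\perp}_{2,\Oc}+\e[S])$.
\end{lemma}

\begin{proof}
Place $\Oc$ in a flat torus $\mathbb T$ so that its complement contains a unit ball. Extend $f^\perp$ and $S$ by zero. Let $W$ be the mean-zero solution of the Stokes and Laplace equations on $\mathbb T$, with $\dv W_u=0$, whose right-hand sides are the last terms in \eqref{eq:moments}. It is given by a bounded Fourier multiplier, which proves the first bound. Let $V$ be the solution for the remaining terms, with $\dv V_u=m_0$. Here we first subtract from each $m_i$ a multiple of a fixed function supported outside $\Oc$, so that its mean vanishes. The Calder\'on--Zygmund estimate gives $\nm V_{L^\infty}\le C\nm V_{W^{1,4}(\mathbb T)}\le C[S]$. The difference $H=U-W-V$ solves the homogeneous equations in $\Oc$ and is therefore smooth. The last assertion follows from \eqref{eq:cons} and the Ne\v cas inequality $\nm{p-p_\Oc}_{L^2}\le C\nm{\nabla p}_{H^{-1}}$.
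\end{proof}

The next lemma transfers the kinetic boundary condition to $U$. It uses only the directions in $\Vc$.

\begin{lemma}\label{lem:strip}
Let $r\le1$ and $\e\le cr$. Suppose that $f$ solves \eqref{eq:L} in $D_{2r}$, with the boundary condition on $\Delta_{2r}$. Put $\Sigma:=D_r\cap\{\ell<\e\}$ and $N^2:=\gn^2+\e^{-1}\nm{f^\perp}^2_{2,D_{2r}}+\e^2[S]^2$. Then, for every $P\in\R$,
\begin{align}
 \e^{-1}\int_\Sigma|U|^2&\le CN^2,\label{eq:strip}\\
 P^2\,\sigma\big(\Delta_{r/2}\cap\{\iota=0\}\big)&\le C\big(N^2+\e^{-1}\nm{p-P}_{L^2(D_r)}^2\big).\label{eq:stripP}
\end{align}
\end{lemma}

\begin{proof}
Let $x\in\Sigma$ and $v\in\Vc$. The backward characteristic reaches a point $x_b\in\Delta_{2r}$ at a time $t_b\le C\e$, and it stays in $D_{2r}\cap\{\ell<\e\}$. Hence
\begin{align}
 \pk f(x,v)=(\iota\J f)(x_b)\sqrt\mu+\Rc(x,v),\label{eq:ray}
\end{align}
where
\[
 \Rc(x,v):=g(x_b,v)-f^\perp(x,v)+\int_0^{t_b}(S-\e^{-1}Lf^\perp)(x-tv,v)\ud t.
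\]
Minkowski's inequality gives $\nm\Rc^2_{L^2(\Sigma\times\Vc)}\le C\e N^2$.

For fixed $x$, the point $x_b$ depends only on $v/|v|$. So the first term on the right of \eqref{eq:ray} lies in the closed subspace of $L^2(\Vc)$ formed by the functions $a(v/|v|)\sqrt\mu$. The distance from $\Pi(p,U)$ to this subspace is independent of $p$. It vanishes only if $s\mapsto s\,u\cdot\omega+\frac12\theta s^2$ is constant for an open set of directions $\omega$, that is, only if $U=0$. Thus this distance is a norm on $\R^4$, and $|U(x)|\le C\nm{\Rc(x,\cdot)}_{L^2(\Vc)}$. This proves \eqref{eq:strip}.

Next consider the pairs $(y+tv,v)$ with $y\in\Delta_{r/2}$, $\iota(y)=0$, $v\in\Vc$ and $0<t<c\e$. They form a subset of $\Sigma\times\Vc$ of measure at least $c\e\,\sigma(\Delta_{r/2}\cap\{\iota=0\})$. On this set, \eqref{eq:ray} gives $|P|\le C(|\Rc|+|U|+|p-P|)$. Square and integrate.
\end{proof}

\section{Elliptic Estimates near the Boundary}\label{sec:elliptic}

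We quote two results. Let $D\subset\R^3$ be a bounded Lipschitz domain with connected boundary and diameter comparable to one. The constants and the exponent $q_0$ below depend only on the Lipschitz character of $D$.

\begin{enumerate}[label=\textup{(S\arabic*)},leftmargin=*]
\item Let $\psi=(\psi_u,\psi_\theta)\in L^2(\partial D)$ with $\int_{\partial D}\psi_u\cdot n=0$. There is a unique Stokes--Fourier field $H$ whose nontangential maximal function is in $L^2(\partial D)$ and whose nontangential limit is $\psi$ almost everywhere. It satisfies $\nm H_{L^2(D)}\le C\nm\psi_{L^2(\partial D)}$. If $\psi$ is Lipschitz, then $H\in H^1(D)$ with trace $\psi$. See \cite{FKV} for the Stokes system and \cite{Ver} for the Laplace equation.
\item There is $q_0\in(3,4)$ such that the following holds for $2\le q\le q_0$. If $u\in H^1_0(D)$ solves $-\Delta u+\nabla\pi=\mathsf f$ and $\dv u=\mathsf k$, then $\nm u_{W^{1,q}}\le C(\nm{\mathsf f}_{W^{-1,q}}+\nm{\mathsf k}_{L^q})$. The analogous estimate holds for the Laplace equation. See \cite{BS,MW} and \cite{JK}.
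\end{enumerate}

We fix $q_0$ for the class of boxes with Lipschitz constant $M$, and put
\[
 \alpha_0:=1-\frac3{q_0},\qquad\alpha:=\frac{\alpha_0}2\in\Big(0,\frac18\Big).
\]
Consider the system
\begin{align}
 -\Delta V_u+\nabla\pi=\dv\mathsf F_u,\qquad\dv V_u=0,\qquad-\Delta V_\theta=\dv\mathsf F_\theta.\label{eq:divF}
\end{align}

\begin{lemma}\label{lem:W1q}
Let $2\le q\le q_0$. If $V\in H^1(D_1)$ solves \eqref{eq:divF} and vanishes on $\Delta_1$, then
\[
 \nm V_{W^{1,q}(D_{1/2})}\le C\big(\nm V_{L^2(D_1)}+\nm{\mathsf F}_{L^q(D_1)}\big).
\]
If $V\in H^1_0(\Om)$ solves \eqref{eq:divF}, then $\nm V_{W^{1,q}(\Om)}\le C\nm{\mathsf F}_{L^q(\Om)}$.
\end{lemma}

\begin{proof}
Normalize $\pi$ to have mean zero on $D_{3/4}$. The Caccioppoli inequality for the Stokes system \cite{GM} and the Ne\v cas inequality bound $\nm V_{H^1(D_{3/4})}+\nm\pi_{L^2(D_{3/4})}$ by the asserted right-hand side. Let $\eta$ be a smooth cutoff that equals one on $D_{1/2}$ and vanishes near the top and the sides of $D_{3/4}$. Apply (S2) to $(\eta V,\eta\pi)$. The commutators lie in $L^2\subset W^{-1,q}$, and $\dv(\eta V_u)=V_u\cdot\nabla\eta\in L^6$. This proves the local estimate. The global estimate follows by a covering, the interior estimate, and the energy inequality.
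\end{proof}

\begin{lemma}\label{lem:local}
Let $H\in L^2(D_1)$ be a Stokes--Fourier field, let $0<t\le\frac18$, and put $N^2:=t^{-1}\int_{D_1\cap\{\ell<t\}}|H|^2$. Then $H=H_1+H_2$ in $D_{1/8}$, where $H_2$ vanishes on $\Delta_{1/8}$ and
\[
 \nm{H_1}_{L^2(D_{1/8})}\le CN,\qquad\nm{H_2}_{W^{1,q_0}(D_{1/8})}\le C\big(\nm H_{L^2(D_1)}+N\big).
\]
In particular, for $0<s\le\frac18$,
\begin{align}
 \Big(\fint_{D_s}|H|^2\Big)^{1/2}\le Cs^{\alpha_0}\nm H_{L^2(D_1)}+Cs^{-3/2}N.\label{eq:local}
\end{align}
\end{lemma}

\begin{proof}
Choose $t'\in(0,t)$ with $\int_{|x'|<1}|H(x',\varphi(x')+t')|^2\ud x'\le N^2$. The field $H$ is smooth on the closure of $D':=D_{3/4}+t'e_3$. Let $\zeta(x')\in[0,1]$ be smooth, equal to one for $|x'|\le\frac12$, and supported in $|x'|<\frac34$. Define $\psi:=\zeta H$ on the bottom of $D'$, $\psi:=0$ on its sides, and $\psi:=(a\zeta e_3,0)$ on its top. Choose $a\in\R$ so that $\psi_u$ has zero flux. Then $|a|\le CN$, and $\psi$ is Lipschitz.

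Let $H_1$ be the solution from (S1) with data $\psi$. It satisfies $\nm{H_1}_{L^2(D')}\le CN$. The field $H_2:=H-H_1\in H^1(D')$ vanishes on $\Delta_{1/2}+t'e_3$, so Lemma~\ref{lem:W1q} bounds it in $W^{1,q_0}(D_{1/4}+t'e_3)$. On $\{\ell\le t'\}$ set $H_1:=H$ and $H_2:=0$. This gives the decomposition. By Morrey's inequality, $|H_2|\le C\ell^{\alpha_0}\nm{H_2}_{W^{1,q_0}}$, and \eqref{eq:local} follows.
\end{proof}

\begin{lemma}\label{lem:global}
There are $t_0,C>0$ such that every Stokes--Fourier field $H\in L^2(\Om)$ satisfies
\[
 \nm H_{L^2(\Om)}^2\le\frac Ct\int_{\{d<t\}}|H|^2\qquad(0<t\le t_0).
\]
In particular, a bounded Stokes--Fourier field with nontangential limit zero almost everywhere vanishes.
\end{lemma}

\begin{proof}
Otherwise there are $t_k\to0$ and fields $H^k$ with $\nm{H^k}_{L^2}=1$ and $t_k^{-1}\int_{\{d<t_k\}}|H^k|^2\to0$. Cover a neighborhood of $\partial\Om$ by finitely many boxes $D_{r_0/8}(y)$ and apply Lemma~\ref{lem:local}, rescaled. In each box, $H_1^k\to0$ in $L^2$, while $H^k_2$ is bounded in $W^{1,q_0}$ and vanishes on $\partial\Om$. Together with interior estimates, this shows that a subsequence converges in $L^2(\Om)$ to a Stokes--Fourier field in $H^1_0(\Om)$. Such a field is zero, which is a contradiction. For the last assertion, let $t\to0$ and use dominated convergence in each chart.
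\end{proof}

\section{Well-Posedness and Uniform Stability}\label{sec:stability}

The constants in Subsections~\ref{ss:int} and \ref{ss:bdry} do not depend on $\iota$. The local estimates apply in $\Om$ and in a Lipschitz cone. In a cone with $S=0$ they hold for all radii, by scaling.

\subsection{Pressure and Interior Estimates}\label{ss:int}

Let $\Oc_r$ be a ball $B_r$ or a box $D_r$ in which \eqref{eq:L} holds, with $\e\le r\le1$. In the case of a ball, put $g=0$. Rescale to $r=1$, and apply \eqref{eq:energy}, the first bound in \eqref{eq:fluxid}, and Lemma~\ref{lem:fluid}. This gives
\begin{align}
 \Big(\fint_{\Oc_{r/2}}|f^\perp|_\nu^2+|p-p_{\Oc_{r/2}}|^2\Big)^{1/2}\le C\Big(\frac\e r\Big)^{1/2}\Big[\Big(\fint_{\Oc_r}|f|_\nu^2\Big)^{1/2}+\gn+r[S]\Big].\label{eq:cacc}
\end{align}

\begin{lemma}\label{lem:pressure}
Let $f$ solve \eqref{eq:L} in $\Om$, with $\nm f_\infty+\gn+[S]\le\Ac$. Then $\nm{f^\perp}_2+\nm{p-p_\Om}_{L^2(\Om)}\le C\Ac\e^{1/2}$. For $y\in\partial\Om$ and $\e\le r\le r_0/2$,
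\begin{align}
 \Big(\fint_{D_r(y)}|p-p_\Om|^2\Big)^{1/2}\le C\Ac\Big(\frac\e r\Big)^{1/2}.\label{eq:pressure}
\end{align}
In a Lipschitz cone with $S=0$, every solution has a pressure $p_\infty$ at infinity, and \eqref{eq:pressure} holds with $p_\infty$ in place of $p_\Om$ for all $r\ge\e$.
\end{lemma}

\begin{proof}
The first bound follows from \eqref{eq:energy} with $\eta=1$ and Lemma~\ref{lem:fluid}. By \eqref{eq:cacc}, $|p_{D_{r/2}}-p_{D_r}|\le C\Ac(\e/r)^{1/2}$. Summing over the dyadic radii between $r$ and $r_0/2$ gives \eqref{eq:pressure}. In a cone we sum to infinity. The limit of $p_{D_R(y)}$ is independent of $y$, since $D_{R/2}(\tilde y)\subset D_R(y)$ for large $R$.
\end{proof}

\begin{proposition}[Interior estimate]\label{prop:int}
Suppose that $\Le f=S$ in $B_R$, where $\e\le R\le1$. Put $\Ac_R:=R^{-3/2}\nm f_{2,B_R}+R[S]$. Then
\begin{align}
 \e^{-3/2}\nm f_{2,B_\e}&\le C\Ac_R,\label{eq:int2}\\
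 \nm f_{\infty,B_{R/4}}&\le C\Big(\Ac_R+\e\nm{\nu^{-1}S}_\infty+\frac\e R\nm f_{\infty,B_R}\Big).\label{eq:int}
\end{align}
\end{proposition}

\begin{proof}
Let $O(r):=\min_{k\in\ker L}(\fint_{B_r}|f-k|_\nu^2)^{1/2}$, with minimizer $k_r$. The function $f-k_r$ solves the same equation as $f$. Apply \eqref{eq:cacc} and Lemma~\ref{lem:fluid} to it in $B_{r/2}$, and use the interior gradient bound for $H$. For $s\le\frac14$ this gives
\[
 O(sr)\le CsO(r)+C_s\big((\e/r)^{1/2}O(r)+r[S]\big).
\]
Choose $s$ small and then $\Lambda$ large. Then $O(sr)\le\frac12O(r)+Cr[S]$ for $\Lambda\e\le r\le R$. So the sum of $O(r_j)$ over the radii $r_j=s^jR\ge\Lambda\e$ is at most $C\Ac_R$. Since $|k_{r_{j+1}}-k_{r_j}|_\nu\le CO(r_j)$, the minimizers are also bounded by $C\Ac_R$. This proves \eqref{eq:int2}, which is trivial if $R<\Lambda\e$.

For \eqref{eq:int} we may assume $\e\le R/8$. Let $\eta$ be a cutoff between $B_{R/4}$ and $B_{R/2}$. Then $\eta f$ has source $\eta S+(v\cdot\nabla\eta)f$. Apply Lemma~\ref{lem:micro}, and bound $\mathcal M_\e(\eta f)$ by \eqref{eq:int2} in balls of radius $R/4$.
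\end{proof}

We record a consequence. Let $f^0=\Pi(P,U^0)$ with $P$ constant, and suppose that $\nm f_\infty$, $\nm{f^0}_\infty$, $[S]$ and $\nm{\nu^{-1}S}_\infty$ are at most $\Ac$. Applying \eqref{eq:int} to $f-f^0(x_0)$ in $B_r=B_r(x_0)$ gives
\begin{align}
 \nm{f-f^0}_{\infty,B_{r/4}}\le C\Big(r^{-3/2}\nm{f-f^0}_{2,B_r}+\osc_{B_r}U^0+\Big(r+\frac\e r\Big)\Ac\Big).\label{eq:upgrade}
\end{align}

\subsection{Boundary Estimate}\label{ss:bdry}

\begin{proposition}[Decay up to the mean pressure]\label{prop:bdry}
Let $f$ solve \eqref{eq:L} in $D_R$, with the boundary condition on $\Delta_R$, where $R\le r_0$ and $\e\le cr_0$. Then, for $0<r\le R$,
\begin{align}
 \nm f_{\infty,D_r}\le C\Big[\Big(\frac{r+\e}R\Big)^\alpha\nm f_{\infty,D_R}+\gn+R[S]+\e\nm{\nu^{-1}S}_\infty+|p_{D_{R/2}}|\Big].\label{eq:bdry}
\end{align}
The norms of $g$ and $S$ are taken on $\Delta_R$ and $D_R$. The constant depends only on $M$.
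\end{proposition}

\begin{proof}
Put $E(r):=(\fint_{D_r}|f|_\nu^2)^{1/2}$, $P(r):=|p_{D_{r/2}}|$ and $G:=\gn+R[S]$.

\step{Step 1: one scale}
We claim that there are $s\in(0,\frac1{64})$ and $\Lambda_0,C_1\ge1$ such that, for $\Lambda_0\e\le r\le R$,
\begin{align}
 E(sr)&\le\tfrac12s^\alpha E(r)+C_1\big(G+P(r)\big),\label{eq:stepE}\\
 P(sr)&\le P(r)+C_1(\e/r)^{1/2}\big(E(r)+G\big).\label{eq:stepP}
\end{align}
For any fixed $s$, \eqref{eq:stepP} follows from \eqref{eq:cacc}. To prove \eqref{eq:stepE}, rescale to $r=1$ and write $E=E(1)$, $P=P(1)$. By \eqref{eq:cacc},
\begin{align}
 \nm{f^\perp}_{2,D_{1/2}}+\nm{p-p_{D_{1/2}}}_{L^2(D_{1/2})}\le C\e^{1/2}(E+G).\label{eq:crude}
\end{align}
The second bound in \eqref{eq:fluxid} now gives $\int_{D_{1/2}}|\ip{vf,f}|\le C(P+\e^{1/2}(E+G))E$. Use \eqref{eq:energy} again, with a cutoff between $D_{1/4}$ and $D_{1/2}$. We obtain the improved estimate
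\begin{align}
 \e^{-1}\nm{f^\perp}^2_{2,D_{1/4}}\le CN^2,\qquad N^2:=G^2+(G+P)E+\e^{1/2}E^2.\label{eq:refined}
\end{align}

Write $U=H+W+V$ in $D_{1/4}$, as in Lemma~\ref{lem:fluid}. Then $\nm W_{L^2}^2\le C\e N^2$, $|V|\le CG$, and $\nm H_{L^2(D_{1/4})}\le C(E+G)$. By Lemma~\ref{lem:strip} and \eqref{eq:refined},
\[
 \e^{-1}\int_{D_{1/8}\cap\{\ell<\e\}}|H|^2\le CN^2.
\]
Apply \eqref{eq:local}, rescaled to $D_{1/8}$. Adding $W$, $V$ and the terms in \eqref{eq:crude}, we find
\[
 E(s)\le Cs^{\alpha_0}E+C_s(N+P).
\]
By Young's inequality, $N\le(\tau+\e^{1/4})E+C_\tau(G+P)$. Choose $s$ so that $Cs^{\alpha_0}\le\frac14s^\alpha$. Then choose $\tau$ small and $\Lambda_0$ large. Since the rescaled Knudsen number is at most $\Lambda_0^{-1}$, this proves \eqref{eq:stepE}.

\step{Step 2: iteration}
Put $r_j:=s^jR$ and $\beta_j:=s^{\alpha j}E(R)+G+P(R)$. Note that $\beta_i\le s^{-\alpha(j-i)}\beta_j$ for $i\le j$. Let $\Lambda\ge\Lambda_0$. Suppose that $r_j\ge\Lambda\e$, and that $E(r_i)\le4C_1\beta_i$ for all $i\le j$. Since $\alpha<\frac12$, \eqref{eq:stepP} gives
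\[
 P(r_j)\le P(R)+5C_1^2\Lambda^{-1/2}\beta_j\sum_{i<j}s^{(\frac12-\alpha)(j-i)}\le P(R)+C_2\Lambda^{-1/2}\beta_j.
\]
Then \eqref{eq:stepE} yields
\[
 E(r_{j+1})\le\big(2C_1+C_1+C_1C_2s^{-\alpha}\Lambda^{-1/2}\big)\beta_{j+1}\le4C_1\beta_{j+1},
\]
provided that $\Lambda^{1/2}\ge C_2s^{-\alpha}$. Fix such a $\Lambda$. By induction, and by comparing averages over boxes of comparable size,
\begin{align}
 E(r)\le C\big[(r/R)^\alpha E(R)+G+P(R)\big]\qquad(\e\le r\le R).\label{eq:campanato}
\end{align}

\step{Step 3: the supremum}
Let $\Lambda'\e\le r\le R/8$, with $\Lambda'$ large. For $x\in D_{3r}$, let $y$ be the boundary point below $x$. The box $D_{5r}(y)$, taken in the same coordinates, lies in $D_{8r}$. Apply \eqref{eq:campanato} in this box, bounding its mean pressure by $CE(8r)$. We get
\[
 \rho^{-3/2}\nm f_{2,D_\rho(y)}\le C(E(8r)+G)\qquad(\e\le\rho\le5r).
\]
If $\ell(x)\le C\e$, take $\rho$ comparable to $\e$. Otherwise take $\rho=\frac32\ell(x)$ and apply \eqref{eq:int2} in $B_{c\ell(x)}(x)\subset D_\rho(y)$. In both cases, the quantity in the definition of $\mathcal M_\e f$ at the point $x$ is at most $C(E(8r)+G)$.

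Let $\eta$ be a cutoff between $D_r$ and $D_{2r}$. Since $\J$ is local in $x$, the function $\eta f$ solves \eqref{eq:L} with boundary data $\eta g$ and source $\eta S+(v\cdot\nabla\eta)f$. Let $\beta(r)$ denote the bracket in \eqref{eq:bdry}. Lemma~\ref{lem:micro} and \eqref{eq:campanato} give
\[
 \nm f_{\infty,D_r}\le C\beta(r)+C\frac\e r\nm f_{\infty,D_{2r}}\le C\beta(r)+\frac14\nm f_{\infty,D_{2r}}.
\]
Iterate until the radius exceeds $R/8$, using $\beta(2r)\le2\beta(r)$. This proves \eqref{eq:bdry} for $\Lambda'\e\le r\le R/8$. Smaller radii follow by monotonicity. The estimate is trivial if $r$ or $\Lambda'\e$ exceeds $R/8$.
\end{proof}

\subsection{Global Estimate}

We first prescribe the mean pressure and add a constant multiplier $\lambda$. This treats open and closed containers together.

\begin{proposition}\label{prop:mult}
Let $0<\e\le\e_0$ and $P\in\R$. There is a unique pair $(f,\lambda)$ with
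\begin{align}
 \Le f=S+\lambda\chi,\qquad f\big|_{\gamma_-}=\iota\sqrt\mu\J f+g,\qquad p_\Om=P.\label{eq:mult}
\end{align}
It satisfies $\nm f_\infty+|\lambda|\le C(\gn+[S]_*+|P|)$. Here $\e_0$ and $C$ depend only on $\Om$, and not on $\iota$.
\end{proposition}

\begin{proof}
Let $\Ac:=\gn+[S]_*+|P|$.

\step{Step 1: the $L^2$ estimate}
Put $\mathcal D:=\e^{-1}\nm{f^\perp}_2^2+\int_{\gamma_+}(1-\iota)f^2$. Since $\int_\Om\ip{\chi,f}=P|\Om|$, \eqref{eq:energy} with $\eta=1$ gives $\mathcal D\le C\Ac(\Ac+\nm f_2+|\lambda|)$. The mass balance is
\begin{align}
 \lambda|\Om|+\int_\Om m_0=\int_{\gamma_+}(1-\iota)f\sqrt\mu-\int_{\gamma_-}(1-\iota)g\sqrt\mu.\label{eq:mass}
\end{align}
Hence $|\lambda|\le C(\mathcal D^{1/2}+\Ac)$. Therefore $\mathcal D+\lambda^2\le CN^2$, where $N^2:=\Ac^2+\Ac\nm f_2$.

Write $U=H+W+V$ in $\Om$. Lemma~\ref{lem:strip} in finitely many charts, together with Lemma~\ref{lem:fluid}, gives $\e^{-1}\int_{\{d<c\e\}}|H|^2\le CN^2$. By Lemma~\ref{lem:global}, $\nm H_{L^2}\le CN$. Using Lemma~\ref{lem:fluid} for $W$, $V$ and $p$, we get $\nm f_2\le CN$. Hence $\nm f_2+|\lambda|\le C\Ac$.

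\step{Step 2: the $L^\infty$ estimate}
Apply \eqref{eq:bdry} at every boundary point, with $R=r_0$ and a small fixed $r$. For small $\e$, this bounds $|f|_w$ on $\{d<cr\}$ by $\frac12\nm f_\infty+C\Ac$. On the rest of $\Om$, \eqref{eq:int} gives the bound $C\e\nm f_\infty+C\Ac$. This proves the estimate, and hence uniqueness.

\step{Step 3: existence}
Let $a>0$. By Lemma~\ref{lem:damped}, there is a solution $f_\chi$ of \eqref{eq:damped} with $s=1$, $S=\chi$ and $g=0$. The energy identity gives $\e\int_\Om\ip{\chi,f_\chi}\ge a\iint f_\chi^2>0$. Adding a multiple of $f_\chi$ to the solution with data $(S,g)$, we solve \eqref{eq:mult} with $S$ replaced by $S-a\e^{-1}f$. Since $[a\e^{-1}f]_*\le Ca\e^{-2}\nm f_\infty$, Step~2 bounds these solutions uniformly as $a\to0$ with $\e$ fixed. A weak-$*$ limit solves \eqref{eq:mult}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:max}]
In a closed container take $P=0$. By \eqref{eq:mass}, $\lambda=-\fint_\Om m_0=0$.

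In an open container, let $(f_1,\lambda_1)$ solve \eqref{eq:mult} with $S=0$, $g=0$ and $P=1$. By \eqref{eq:energy}, $\e^{-1}\nm{f_1^\perp}_2^2\le C\lambda_1$. Apply \eqref{eq:stripP} and Lemma~\ref{lem:fluid} in a chart where $\{\iota=0\}$ has positive measure. This gives $1\le C(\lambda_1+\e)$, so $\lambda_1\ge c$ for small $\e$. For general data, exactly one value of $P$ therefore gives $\lambda=0$, and it satisfies $|P|\le C(\gn+[S]_*)$. In both cases,
\begin{align}
 \nm f_\infty\le C(\gn+[S]_*).\label{eq:maxstar}
\end{align}
This implies \eqref{eq:max}.
\end{proof}

We denote the solution by $\Sc_\e(S,g)$. In a closed container we define $\Sc_\e(S,g)$ for every $S$, as the solution of \eqref{eq:mult} with $P=0$. It still satisfies \eqref{eq:maxstar}.

\section{Wedge Layer and Side Layer}\label{sec:layers}

\begin{proof}[Proof of Theorem~\ref{thm:cone}\textup{(1)}]
Lemma~\ref{lem:pressure} gives the pressure at infinity. Suppose that $g=0$ and $p_\infty=0$. By \eqref{eq:bdry} and \eqref{eq:pressure} with $\e=1$,
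\[
 \nm\Phi_{\infty,D_r}\le C\Big[\Big(\frac{r+1}R\Big)^\alpha+R^{-1/2}\Big]\nm\Phi_\infty.
\]
Letting $R\to\infty$ proves uniqueness.

For existence, apply Proposition~\ref{prop:mult} in the fixed domain $D_1(0)\subset\Kc$, with $S=0$ and $P=p_\infty$. On $\Delta_1$ use the data $\iota(x/\e)$ and $g(x/\e,v)$. On the rest of the boundary take $\iota=0$ and $g=0$. Since the constant is independent of $\iota$, the solutions $(f^\e,\lambda^\e)$ are bounded by $C(\gn+|p_\infty|)$. The function $\Phi^\e(Y):=f^\e(\e Y)$ solves $v\cdot\nabla_Y\Phi^\e+L\Phi^\e=\e\lambda^\e\chi$ in $D_{1/\e}$, with the required boundary condition on $\Delta_{1/\e}$. By \eqref{eq:pressure}, its pressure satisfies $\fint_{D_R}|p-p_\infty|^2\le C/R$ for $1\le R\le c/\e$. A weak-$*$ limit as $\e\to0$ solves \eqref{eq:cone} and inherits both bounds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cone}\textup{(2)}]
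Take $n=-e_3$ and normalize $\gn+|p_\infty|\le1$. By uniqueness, $\Phi$ is invariant under tangential translations. Hence
\begin{align}
 \frac12\frac{\mathrm d}{\mathrm dz}\ip{v_3\Phi,\Phi}=-\ip{L\Phi,\Phi},\label{eq:1d}
\end{align}
and therefore $\int_0^\infty|\Phi^\perp|_\nu^2\ud z\le C$.

By \eqref{eq:cons}, $u_3$ and $p+\ip{\sA_{33},\Phi^\perp}$ are constant. If $\iota=1$, the mass flux at the wall is zero, so $u_3=0$. By \eqref{eq:moments}, the functions
\[
 \kappa_1u_i+\ip{v_3\hat\sA_{i3},\Phi^\perp}\quad(i=1,2),\qquad\tfrac52\kappa_2\theta+\ip{v_3\hat\sB_3,\Phi^\perp}
\]
are affine in $z$. They are bounded, and hence constant. So there is $\E$ with $|\Phi-\Pi(p_\infty,\E)|_\nu\le C|\Phi^\perp|_\nu$. Apply \eqref{eq:int} to $\Phi-\Pi(p_\infty,\E)$ in a ball of radius $z/2$ centered at height $z$. This gives \eqref{eq:milne}.

By linearity, it remains to find the end state for $g=0$ and $p_\infty=1$. If $\iota=1$, then $\Phi=\sqrt\mu$ and $\E=0$. If $\iota=0$, rotational symmetry gives $\E=(c_*n,c_{**})$. Integrating \eqref{eq:1d} and using $\ip{v\pk f,\pk f}=2pu$, we obtain
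\[
 c_*=\int_0^\infty\ip{L\Phi,\Phi}\ud z+\frac12\int_{v_3<0}|v_3|\Phi(0,v)^2\ud v.
\]
If $c_*=0$, then $L\Phi=0$ and $\Phi(0,\cdot)=0$. The equation then gives $\Phi=0$, which contradicts $p_\infty=1$.
\end{proof}

\section{Limit of the Linear Problem}\label{sec:linear}

We treat the boundary data and the source separately. Put $f^\e_L:=\Sc_\e(0,g)$. Let $p^\e$ be its mean pressure, and let $U^\e=(u^\e,\theta^\e)$ be its velocity and temperature.

\begin{proposition}\label{prop:linlimit}
There is a unique bounded Stokes--Fourier field $H$ with nontangential limit $\E(\cdot\,;p^0)$ almost everywhere. Put $f^0_L:=\Pi(p^0,H)$. Then $p^\e\to p^0$, and $\nm{f_L^\e-f_L^0}_{\infty,\Oc}\to0$ for every $\Oc\Subset\Om$.
\end{proposition}

\begin{proof}\leavevmode
\step{Step 1: interior compactness}
By Theorem~\ref{thm:max}, $\nm{f^\e_L}_\infty\le C$. By Lemmas~\ref{lem:pressure} and \ref{lem:fluid}, $U^\e=H^\e+W^\e$ with $\nm{W^\e}_{L^2}\le C\e^{1/2}$, and $\nm{f_L^\e-\Pi(p^\e,H^\e)}_2\le C\e^{1/2}$. Pass to a subsequence along which $p^\e\to P$ and $H^\e\to H$ locally uniformly. The field $H$ is bounded. By \eqref{eq:upgrade}, $f_L^\e\to\Pi(P,H)$ locally uniformly.

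\step{Step 2: blow-up at almost every boundary point}
Work in one chart, and extend $g$ by zero to $v\cdot n\ge0$. Almost every $y=(y',\varphi(y'))$ has the following properties. The function $\varphi$ is differentiable at $y'$, the data $g(y,\cdot)$ satisfy \eqref{eq:adm}, and $y'$ is a Lebesgue point of $\nabla\varphi$, of $\iota$, and of $g$ as an $L^2_v$-valued function. Fix such a point.

Put $\Phi^\e(Y):=f^\e_L(y+\e Y)$. This function is defined above the graph of $\varphi_\e(Y'):=\e^{-1}(\varphi(y'+\e Y')-\varphi(y'))$, and we extend it by zero. Let $T^\e(Y',v)$ be its trace on the graph, and let $N_\e:=(\nabla\varphi_\e,-1)$. For $\psi\in C_c^\infty(\R^3\times\R^3)$ and small $\e$, Green's formula reads
\[
 \iint\Phi^\e\,(L\psi-v\cdot\nabla_Y\psi)\ud Y\ud v+\iint T^\e\,\psi(Y',\varphi_\e(Y'),v)\,(v\cdot N_\e)\ud Y'\ud v=0.
\]
The functions $\varphi_\e$ converge locally uniformly to a linear function. The functions $N_\e$, and the rescaled $\iota$ and $g$, are bounded and converge locally in measure to their values at $y$. Let $(\Phi,T)$ be a weak-$*$ limit point of $(\Phi^\e,T^\e)$. We may pass to the limit in Green's formula and in the boundary condition, since each product has only one weakly convergent factor. Thus $\Phi$ solves \eqref{eq:cone} in the tangent half-space, with trace $T$ and data $\iota(y),g(y,\cdot)$. By \eqref{eq:pressure}, its pressure at infinity is $P$. By Theorem~\ref{thm:cone}(1), $\Phi$ is the half-space solution $\Phi_y$ with these data and this pressure. Hence $\Phi^\e\to\Phi_y$ weakly-$*$ along the whole subsequence of Step~1.

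\step{Step 3: the boundary value of $H$}
Let $D:=D_{r_0/2}$. Choose $\zeta\in C_c^\infty(\Vc)$ with $\zeta\ge0$ and $\int\zeta=1$. For $\Lambda\ge1$ and $x\in\overline D$, define
\[
 \widetilde U^\e(x):=\int U^\e(x+\Lambda\e Z)\zeta(Z)\ud Z,
\]
and define $\widetilde H^\e$ and $\widetilde W^\e$ in the same way. For small $\e$, $\widetilde H^\e$ is a Stokes--Fourier field in a neighborhood of $\overline D$. Since $\sigma(\partial D\cap B_\rho)\le C\rho^2$ for every ball,
\[
 \int_{\partial D}|\widetilde W^\e|^2\ud\sigma\le\frac C{\Lambda\e}\nm{W^\e}_{L^2}^2\le\frac C\Lambda.
\]
For almost every $y\in\Delta_{r_0/2}$, Step~2 shows that $\widetilde U^\e(y)$ converges as $\e\to0$. By \eqref{eq:milne}, the limit is $\E(y;P)+O(\Lambda^{-1/2})$. In particular $\E(\cdot\,;P)$ is measurable, and by \eqref{eq:affine} so is $\E(\cdot\,;p)$ for every $p$. On $\partial D\cap\Om$, Step~1 gives $\widetilde U^\e\to H$ pointwise.

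Let $\psi_*:=\E(\cdot\,;P)$ on $\Delta_{r_0/2}$ and $\psi_*:=H$ on $\partial D\cap\Om$. Since $\widetilde U^\e$ is bounded, dominated convergence gives
\[
 \limsup_{\e\to0}\nm{\widetilde H^\e-\psi_*}_{L^2(\partial D)}\le C\Lambda^{-1/2}.
\]
Choose a diagonal sequence with $\Lambda\to\infty$ and $\Lambda\e\to0$. Along it, $\widetilde H^\e\to\psi_*$ in $L^2(\partial D)$ and $\widetilde H^\e\to H$ locally in $D$. Hence $\psi_*$ has zero flux, and $H$ is the solution in (S1) with data $\psi_*$. So $H$ has the nontangential limit $\E(\cdot\,;P)$ almost everywhere on $\partial\Om$.

\step{Step 4: the pressure}
Use a partition of unity, and translate $H$ in the direction $e_3$ in each chart. The divergence theorem and dominated convergence give
\begin{align}
 \int_\Om H_u\cdot\nabla\phi\ud x=\int_{\partial\Om}\phi\,\E_u(\cdot\,;P)\cdot n\ud\sigma\qquad(\phi\in C^\infty(\overline\Om)).\label{eq:gauss}
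\end{align}
Taking $\phi=1$ shows that $P=p^0$ in an open container. In a closed container, $P=0=p^0$. By Lemma~\ref{lem:global}, $H$ is unique, so the whole family converges.
\end{proof}

For sources with $\pk S=0$, put $\mathcal T_\e S:=\Sc_\e(S,0)$ and $\mathcal T_0S:=\Pi(0,V)$, where $V\in H_0^1(\Om)$ solves
\begin{align}
 -\kappa_1\Delta V_u+\nabla\pi=-\dv\ip{\hat\sA,S},\qquad\dv V_u=0,\qquad-\tfrac52\kappa_2\Delta V_\theta=-\dv\ip{\hat\sB,S}.\label{eq:T0}
\end{align}
By Lemma~\ref{lem:W1q},
\begin{align}
 \nm V_{C^{\alpha_0}(\overline\Om)}\le C\nm V_{W^{1,q_0}(\Om)}\le C\big\lVert\,|S|_2\big\rVert_{L^{q_0}(\Om)}.\label{eq:T0bound}
\end{align}

\begin{proposition}\label{prop:T}
If $\pk S=0$, then $\nm{\mathcal T_\e S-\mathcal T_0S}_\infty\le C\e^{\alpha/8}\nm{\nu^{-1}S}_\infty$.
\end{proposition}

\begin{proof}
Let $\nm{\nu^{-1}S}_\infty=1$ and $f:=\mathcal T_\e S$. Then $\nm f_\infty\le C$. Since $\ip{S,f}=\ip{S,f^\perp}$, \eqref{eq:energy} gives $\nm{f^\perp}_2\le C\e$. By Lemma~\ref{lem:fluid}, $\nm{p-p_\Om}_{L^2}+\nm W_{L^2}\le C\e$. Lemma~\ref{lem:strip} gives $\e^{-1}\int_{\{d<c\e\}}|U|^2\le C\e$. In an open container it also gives $p_\Om^2\le C\e$, and in a closed container $p_\Om=0$.

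Let $V$ solve \eqref{eq:T0}. Since $V\in H^1_0$, we have $\e^{-1}\int_{\{d<c\e\}}|V|^2\le C\e$. By \eqref{eq:moments}, $U-W-V$ is a Stokes--Fourier field. Lemma~\ref{lem:global} now yields $\nm{f-\mathcal T_0S}_2\le C\e^{1/2}$.

Let $r:=\e^{1/4}$. Where $d>r$, \eqref{eq:upgrade} and \eqref{eq:T0bound} bound the error by $C(\e^{1/8}+r^{\alpha_0})$. Where $d\le r$, we have $|V|\le Cr^{\alpha_0}$. There \eqref{eq:bdry} with $R=r^{1/2}$, combined with \eqref{eq:pressure}, gives $|f|_w\le Cr^{\alpha/2}$.
\end{proof}

\section{Nonlinear Hydrodynamic Limit}\label{sec:nonlinear}

Let $X$ be the Banach space of functions on $\Om\times\R^3$ with norm $\nm\cdot_\infty$, and let $X_\varrho$ be its closed ball of radius $\varrho$. We look for $f^\e=f_L^\e+h$. The limiting equation is $h=\Nc(h)$, where
\[
 \Nc(h):=\mathcal T_0\Gamma(f_L^0+h,f_L^0+h).
\]
By \eqref{eq:Gamma} and \eqref{eq:T0bound}, $\Nc$ is a continuous quadratic map of $X$ that takes bounded sets to relatively compact sets. A fixed point has the form $\Pi(0,V)$ with $V\in W_0^{1,q_0}(\Om)$. By \eqref{eq:conv}, \eqref{eq:T0} and Proposition~\ref{prop:linlimit}, $U=H+V$ is then a bounded solution of \eqref{eq:NSF}.

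\subsection{Reduction and Positivity}

To obtain nonnegative solutions we use a truncation of the kind introduced by Arkeryd and Nouri \cite{AN}. Put
\begin{align}
 \omega_\e:=\e^{\alpha/8}+\big\lVert\,|f_L^\e-f^0_L|_w\big\rVert_{L^{q_0}(\Om)}.\label{eq:omega}
\end{align}
By Theorem~\ref{thm:max} and Proposition~\ref{prop:linlimit}, $\omega_\e\to0$.

\begin{lemma}\label{lem:reduce}
Fix $\varrho>0$. For small $\e$ there is a map $\Rc_\e\colon X_\varrho\to X$ with the following properties.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item The supremum norm and the Lipschitz constant of $\Rc_\e$ tend to zero as $\e\to0$.
\item For $h\in X_\varrho$, the equation $h=\Nc(h)+\Rc_\e(h)$ holds if and only if $f=f_L^\e+h$ solves \eqref{eq:NL} and $F=\mu+\e\sqrt\mu f\ge0$.
\item If $h\in X_\varrho$ and $f^\e_L+h$ solves \eqref{eq:NL}, then $\nm{h-\Nc(h)}_\infty\le C\omega_\e$.
\end{enumerate}
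In a closed container, \eqref{eq:NL} includes the normalization $p_\Om=0$.
\end{lemma}

\begin{proof}\leavevmode
\step{Step 1: the original equation}
The boundary term $\e\iota g^\e\J f$ is admissible and has norm at most $C\e\nm f_\infty$. By a Neumann series we may add it to the linear boundary condition. The resulting solution operator $\Sc'_\e$ satisfies
\[
 \nm{(\Sc_\e'-\Sc_\e)(S,\tilde g)}_\infty\le C\e(|\tilde g|_{\infty,-}+[S]_*).
\]
With $f=f_L^\e+h$, problem \eqref{eq:NL} is equivalent to $h=\Nc(h)+\Rc^1_\e(h)$, where
\[
 \Rc^1_\e(h):=\Sc_\e'(\Gamma(f,f),g^\e)-f_L^\e-\Nc(h).
\]
Up to terms of size $O(\e)$, which come from $\Sc'_\e-\Sc_\e$ and $g^\e-g$, this equals
\[
 (\mathcal T_\e-\mathcal T_0)\Gamma(f,f)+\mathcal T_0\Gamma(f_L^\e-f_L^0,\,f_L^\e+f_L^0+2h).
\]
By Proposition~\ref{prop:T}, \eqref{eq:Gamma} and \eqref{eq:T0bound}, the supremum norm and the Lipschitz constant of $\Rc^1_\e$ on $X_\varrho$ are at most $C\omega_\e$. This proves (iii).

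\step{Step 2: the truncation}
Let $k:=\max\{-f-\e^{-1}\sqrt\mu,0\}$. The positive and negative parts of $F$ are $F_+=\mu+\e\sqrt\mu(f+k)$ and $F_-=\e\sqrt\mu\,k$. Set
\[
 \Rc_\e^2(h):=\Sc_\e'\big(\Gamma(k,k+2f)+\e^{-1}Kk,\,0\big),\qquad\Rc_\e:=\Rc^1_\e+\Rc_\e^2.
\]
The map $f\mapsto k$ is pointwise $1$-Lipschitz, and $|k|\le|f|$. Since $|f|\le Cw^{-1}$, the function $k$ is supported in $\{e^{-|v|^2/20}\le C\e\}$. Every function $\tilde k$ supported in this set satisfies
\[
 |e^{|v|^2/20}\tilde k|_\infty\le C\e^3|\tilde k|_w .
\]
By \eqref{eq:K} and \eqref{eq:Kint}, it follows that $[\e^{-1}K\tilde k]_*\le(C\e+C\tau+C_\tau\e^3)\nm{\tilde k}_\infty$ for every $\tau>0$. By \eqref{eq:Gamma} with $\beta=\frac1{20}$ and $\beta=\frac15$, we have $[\Gamma(\tilde k,\tilde f)]_*\le C\e\nm{\tilde k}_\infty\nm{\tilde f}_\infty$. We apply these bounds to $k$ and to the difference of two such functions. With \eqref{eq:maxstar}, this proves (i).

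\step{Step 3: positivity}
If $F\ge0$, then $k=0$ and $\Rc_\e^2(h)=0$. To prove (ii), it therefore suffices to show that $h=\Nc(h)+\Rc_\e(h)$ implies $F\ge0$. In terms of $F$, this equation says that \eqref{eq:BC} holds and
\begin{align}
 \e v\cdot\nabla_xF=Q(F_+,F_+)+\nu F_-+\e^2\lambda\sqrt\mu\,\chi.\label{eq:trunc}
\end{align}
Here $\lambda=0$ in an open container. In a closed container, integration of \eqref{eq:trunc} gives $\e^2\lambda|\Om|=-\iint\nu F_-$.

On $\gamma_-$ we have $F=(\mu+\e\sqrt\mu g^\e)(1+\e\iota\J f)\ge0$ for small $\e$. Where $F<0$, the loss term of $Q(F_+,F_+)$ vanishes and the gain term is nonnegative. So along almost every chord,
\[
 \e v\cdot\nabla_xF_-+\nu F_-\le\e^2|\lambda|\sqrt\mu\,\chi,
\]
with initial value zero. Hence $\nu F_-\le\e^2|\lambda|\sqrt\mu\chi$. Also $F_-=0$ for $|v|\le1$. In a closed container we get $|\lambda|\le|\lambda|\int_{|v|>1}\sqrt\mu\chi\ud v$. The integral is smaller than one, so $\lambda=0$. In both cases $F_-=0$.
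\end{proof}

\subsection{A Priori Bound for the Fluid Problem}

The following lemma is the argument of Leray and Hopf \cite{Galdi}, adapted to bounded boundary values.

\begin{lemma}\label{lem:leray}
If \eqref{eq:flux} holds, then the solutions of $h=\tau\Nc(h)$, $0\le\tau\le1$, form a bounded subset of $X$.
\end{lemma}

\begin{proof}\leavevmode
\step{Step 1: a vector potential}
Place $\Om$ in a flat torus $\mathbb T$, and let $O$ be a component of $\mathbb T\setminus\overline\Om$. Its boundary is a union of components of $\partial\Om$. By \eqref{eq:flux} and the trace and Poincar\'e inequalities,
\[
 \Big|\int_{\partial O}\phi\,\E_u\cdot n\ud\sigma\Big|\le C\nm{\nabla\phi}_{L^1(O)}.
\]
By the Hahn--Banach theorem and \eqref{eq:gauss}, $H_u$ extends to a bounded divergence-free field on $\mathbb T$. This field is the sum of a constant $(c_1,c_2,c_3)$ and the curl of a field in $W^{1,4}(\mathbb T)$ that is smooth in $\Om$. In $\Om$, the constant is the curl of $(0,c_3x_1,c_1x_2-c_2x_1)$. Thus $H_u=\curl\Psi$, with $\Psi$ bounded and smooth in $\Om$.

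Given $\eta>0$, take Hopf's cutoff $\zeta$. It is smooth, equals one near $\partial\Om$, is supported in $\{d<\eta\}$, and satisfies $0\le\zeta\le1$ and $|\nabla\zeta|\le\eta/d$. Put $a:=\curl(\zeta\Psi)$ and $a':=H_u-a$. Both fields are bounded and divergence-free, $a'\in C_c^\infty(\Om)$, and $|a|\le C\eta/d$.

\step{Step 2: energy and bootstrap}
Write $h=\Pi(0,V)$, $(u,\theta):=H+V$ and $z:=V_u+a'\in H_0^1(\Om)$. Then $u=a+z$. Test the momentum equation with $z$. Since $\int u_jz_i\partial_jz_i=0$, Hardy's inequality gives
\[
 \kappa_1\int\nabla V_u:\nabla z=\tau\int(a_j+z_j)a_i\partial_jz_i\le C_\eta\nm{\nabla z}_{L^2}+C\eta\nm{\nabla z}_{L^2}^2.
\]
For small $\eta$, this bounds $V_u$ in $H^1$. Testing the temperature equation with $V_\theta$ gives $\kappa_2\nm{\nabla V_\theta}_{L^2}\le\nm{H_\theta}_{L^\infty}\nm u_{L^2}$. Hence $(u,\theta)$ is bounded in $L^6$. Lemma~\ref{lem:W1q} with $q=3$ bounds $V$ in $W^{1,3}\subset L^{2q_0}$. With $q=q_0$ it then bounds $V$ in $W^{1,q_0}\subset L^\infty$.
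\end{proof}

\subsection{Proof of the Limit Theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]\leavevmode
\step{Small data}
Choose $\varrho_0$ and then $\eta_0$ so small that $\nm{f_L^\e}_\infty\le\varrho_0/4$, and that $\Nc$ maps $X_{2\varrho_0}$ into $X_{\varrho_0/4}$ with Lipschitz constant at most $\frac14$. For small $\e$, the map $\Nc+\Rc_\e$ is a contraction of $X_{2\varrho_0}$ with values in $X_{\varrho_0/2}$. Lemma~\ref{lem:reduce}(ii) gives existence and uniqueness.

\step{Large data}
By Lemma~\ref{lem:leray}, for some $\varrho$ the map $I-\Nc$ has Leray--Schauder degree one in the interior of $X_\varrho$, and its norm has a positive lower bound on $\partial X_\varrho$. Choose $\varrho'$ with $\Nc(X_\varrho)\subset X_{\varrho'-1}$, and apply Lemma~\ref{lem:reduce} on $X_{\varrho'}$. For $\xi\in X_{\varrho'-1}$ and small $\e$, the equation $h=\xi+\Rc_\e(h)$ has a unique solution $h=\Xi_\e(\xi)\in X_{\varrho'}$. The map $\Xi_\e$ is continuous and converges uniformly to the identity. So $\Xi_\e\circ\Nc$ is compact and uniformly close to $\Nc$ on $X_\varrho$. By stability of the degree, it has a fixed point. This point solves $h=\Nc(h)+\Rc_\e(h)$, and Lemma~\ref{lem:reduce}(ii) applies.

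\step{The limit}
Let $h^\e:=f^\e-f^\e_L$. By Lemma~\ref{lem:reduce}(iii) and the compactness of $\Nc$, a subsequence satisfies
\begin{align}
 \nm{h^\e-h^0}_\infty\to0,\qquad h^0=\Nc(h^0).\label{eq:hconv}
\end{align}
Together with Proposition~\ref{prop:linlimit}, this proves the convergence to a solution of \eqref{eq:NSF}. For small data, $h^0$ is the unique fixed point of $\Nc$ in $X_{2\varrho_0}$, so the whole family converges.
\end{proof}

\section{Wedge Matching in Polyhedral Domains}\label{sec:matching}

Let Assumption~\ref{ass:poly} hold, and fix $b:=\alpha/16$. Put $Z_{-1}:=\varnothing$. For $y\in Z_k\setminus Z_{k-1}$, let
\[
 R(y):=c\min\{1,\dist(y,Z_{k-1})\}.
\]
If $c$ is small, then in $D_{R(y)}(y)$ the domain and its faces agree with those of the tangent cone at $y$.

Let $R\le R(y)$. The difference $f_L^\e(x)-\Phi_y^{p^\e}(\frac{x-y}\e)$ solves \eqref{eq:L} in $D_R(y)$, with $S=0$ and boundary data of size $O(R)$. By Lemma~\ref{lem:pressure}, applied to both terms, its mean pressure on $D_{R/2}(y)$ is $O((\e/R)^{1/2})$. Proposition~\ref{prop:bdry} therefore gives the matching estimate
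\begin{align}
 \Big|f^\e_L(x)-\Phi_y^{p^\e}\Big(\frac{x-y}\e\Big)\Big|_w\le C\Big[\Big(\frac{|x-y|+\e}R\Big)^\alpha+R\Big],\qquad x\in D_R(y).\label{eq:match}
\end{align}
By Theorem~\ref{thm:cone}(1), $\Phi^p_y$ is invariant under translations along the open edge or face that contains $y$. It is Lipschitz in $(y,p)$ there, in the norm $\nm\cdot_\infty$. Hence \eqref{eq:app} defines a measurable function. By approximating $y$ from a countable dense set, we may also use \eqref{eq:match} with $y$ depending on $x$.

\begin{lemma}\label{lem:polyrate}
We have $|p^\e-p^0|+\nm{f_L^\e-f_L^0}_2\le C\e^{\alpha/4}$. Moreover, $|f_L^\e-f_L^0|_w\le C\e^b$ on $\{d\ge\e^b\}$.
\end{lemma}

\begin{proof}
Put $t:=\e^{1/2}$. Let $\Sigma'$ be the set of points with $d(x)<t$ and $\dist(x,Z_1)\ge t^{1/2}$. The rest of $\{d<t\}$ has measure at most $Ct^{3/2}$. For $x\in\Sigma'$, the nearest boundary point $y$ lies in an open face, and $\nabla d(x)=-n(y)$. Apply \eqref{eq:match} with $R=ct^{1/2}$ and use \eqref{eq:milne}. This gives
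\[
 |U^\e(x)-\E(y;p^\e)|\le C\big(t^{\alpha/2}+(1+d(x)/\e)^{-1/2}\big).
\]
Letting the Knudsen number tend to zero in \eqref{eq:match}, with $R$ fixed, gives $|H(x)-\E(y;p^0)|\le Ct^{\alpha/2}$. Hence, by \eqref{eq:affine},
\begin{align}
 \frac1t\int_{\Sigma'}\big|U^\e-H-(p^\e-p^0)(1-\iota(y))(c_*n(y),c_{**})\big|^2\ud x\le C\Big(t^\alpha+\frac\e t|\ln\e|\Big)\le C\e^{\alpha/2}.\label{eq:stripdiff}
\end{align}
The fields $u^\e$ and $H_u$ are bounded and divergence-free. Testing with $\min\{d,t\}$ gives $\int_{\{d<t\}}(u^\e-H_u)\cdot\nabla d=0$. In an open container, the part of $\Sigma'$ where $\iota(y)=0$ has measure at least $ct$. So \eqref{eq:stripdiff} implies $|p^\e-p^0|\le C\e^{\alpha/4}$. In a closed container, $p^\e=p^0$. In both cases,
\begin{align}
 \frac1t\int_{\{d<t\}}|U^\e-H|^2\le C\e^{\alpha/2}.\label{eq:stripfinal}
\end{align}
Since $t^{-1}\nm{W^\e}_{L^2}^2\le C\e^{1/2}$, the same bound holds for $H^\e-H$. Lemmas~\ref{lem:global} and \ref{lem:pressure} give the $L^2$ estimate.

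Finally, let $d(x)\ge\e^b$ and apply \eqref{eq:upgrade} with $r=\e^{2b}$. Since $|\nabla H|\le C/d$ and $\alpha/4=4b$, every term is at most $C\e^b$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:poly}]
Write $f^\e=f_L^\e+h^\e$ and $\Pi(p^0,U)=f^0_L+h^0$. The sequence $h^\e$ is relatively compact in $X$ and converges locally to $h^0$. So \eqref{eq:hconv} holds along the whole sequence.

\step{Step 1: the layers}
Suppose that $y=y(x)$ is defined, with index $k$. Put $\delta_{-1}:=\e^{b/8}$, so that $\delta_k=\delta_{k-1}^2$. By minimality of $k$, $\dist(y,Z_{k-1})\ge\delta_{k-1}/2$ for small $\e$. Apply \eqref{eq:match} with $R=c\delta_{k-1}$, and replace $p^\e$ by $p^0$ using Lemma~\ref{lem:polyrate}. We obtain
\[
 |f_L^\e(x)-f^\e_{\rm app}(x)|_w\le C\delta_{k-1}^\alpha\le C\e^{\alpha b/8}.
\]
At these points, $|h^0(x)|_w\le Cd(x)^{\alpha_0}\le C\e^{\alpha b/8}$ by \eqref{eq:T0bound}. At all other points $d(x)\ge\e^b$, and Lemma~\ref{lem:polyrate} applies. Therefore
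\[
 \nm{f^\e-f^\e_{\rm app}}_\infty\le C\e^{\alpha b/8}+\nm{h^\e-h^0}_\infty\to0.
\]

\step{Step 2: the rate}
The derivative $\Nc'(h^0)$ is compact. An element of the kernel of $I-\Nc'(h^0)$ has the form $\Pi(0,V)$, where $V\in H_0^1(\Om)$ solves the linearized fluid equations. So $I-\Nc'(h^0)$ is invertible if $U$ is nondegenerate. For small data it is invertible because $\nm{\Nc'(h^0)}\le\frac14$. By Lemma~\ref{lem:reduce}(iii),
\[
 \nm{h^\e-h^0}_\infty\le C\omega_\e+C\nm{h^\e-h^0}_\infty^2.
\]
The last term is absorbed for small $\e$. By Lemma~\ref{lem:polyrate} and \eqref{eq:omega}, $\omega_\e\le C\e^{b/4}$. This proves \eqref{eq:rate} with $q=\alpha b/8$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cone}\textup{(3)}]
Normalize $\gn+|p_\infty|\le1$, and put $f^\e(x):=\Phi(x/\e)$. Let $Z_1$ be the union of the edges of $\Kc$. The derivation of \eqref{eq:match} applies to $f^\e$ at every point $y$ of an open face, with $p^\e=p_\infty$.

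By \eqref{eq:cacc} and Lemma~\ref{lem:fluid}, a subsequence of $f^\e$ converges in $L^2_{\rm loc}$ to $f^0=\Pi(p_\infty,H)$, where $H$ is a bounded Stokes--Fourier field. By \eqref{eq:match} and \eqref{eq:milne}, $H$ attains the end states on the open faces. There is only one such field. Indeed, apply \eqref{eq:local} to the difference $H'$ of two of them, rescaled from $D_R$, and let $t\to0$. This gives $\fint_{D_r}|H'|^2\le C(r/R)^{2\alpha_0}$, and we let $R\to\infty$. By uniqueness, $H$ is homogeneous of degree zero.

Let $y\in\partial\Kc$. The proof of \eqref{eq:stripfinal} applies in $D_1(y)$, uniformly in $y$ and for all small $\e$. Use Lemmas~\ref{lem:fluid} and \ref{lem:pressure}, and apply \eqref{eq:local} with $t=\e^{1/2}$ and $s=\e^b$. We obtain
\[
 s^{-3/2}\nm{f^\e-f^0}_{2,D_s(y)}\le C\big(s^{\alpha_0}+s^{-3/2}\e^{\alpha/4}\big)\le Cs^\alpha.
\]
Now apply \eqref{eq:upgrade} in the ball with center $y+\frac s2e_3$ and radius $cs^{1+\alpha/3}$. This gives $|f^\e-f^0|_w\le Cs^{\alpha/3}$ near the center. By homogeneity, $|\Phi-f^0|_w\le C\e^{\alpha b/3}$ near every point $Y$ with $\ell(Y)=\frac12\e^{b-1}$. Since $\e$ is arbitrary and $\ell\simeq d$, the assertion follows with $q=\alpha b/3$.
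\end{proof}

\begin{thebibliography}{99}

\bibitem{AN} L.~Arkeryd and A.~Nouri, \emph{The stationary nonlinear Boltzmann equation in a Couette setting with multiple, isolated $L^q$-solutions and hydrodynamic limits}, J. Stat. Phys. 118 (2005).

\bibitem{AS} S.~N. Armstrong and C.~K. Smart, \emph{Quantitative stochastic homogenization of convex integral functionals}, Ann. Sci. \'Ec. Norm. Sup\'er. 49 (2016).

\bibitem{AL} M.~Avellaneda and F.-H. Lin, \emph{Compactness methods in the theory of homogenization}, Comm. Pure Appl. Math. 40 (1987).

\bibitem{BCN} C.~Bardos, R.~E. Caflisch, and B.~Nicolaenko, \emph{The Milne and Kramers problems for the Boltzmann equation of a hard sphere gas}, Comm. Pure Appl. Math. 39 (1986).

\bibitem{BGL} C.~Bardos, F.~Golse, and C.~D. Levermore, \emph{Fluid dynamic limits of kinetic equations. I. Formal derivations}, J. Stat. Phys. 63 (1991).

\bibitem{BS} R.~M. Brown and Z.~Shen, \emph{Estimates for the Stokes operator in Lipschitz domains}, Indiana Univ. Math. J. 44 (1995).

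\bibitem{CIP} C.~Cercignani, R.~Illner, and M.~Pulvirenti, \emph{The Mathematical Theory of Dilute Gases}, Springer, 1994.

\bibitem{CGS} F.~Coron, F.~Golse, and C.~Sulem, \emph{A classification of well-posed kinetic layer problems}, Comm. Pure Appl. Math. 41 (1988).

\bibitem{DK} B.~E.~J. Dahlberg and C.~E. Kenig, \emph{$L^p$ estimates for the three-dimensional system of elastostatics on Lipschitz domains}, in Analysis and Partial Differential Equations, Dekker, 1990.

\bibitem{EGKM} R.~Esposito, Y.~Guo, C.~Kim, and R.~Marra, \emph{Stationary solutions to the Boltzmann equation in the hydrodynamic limit}, Ann. PDE 4 (2018).

\bibitem{FKV} E.~B. Fabes, C.~E. Kenig, and G.~C. Verchota, \emph{The Dirichlet problem for the Stokes system on Lipschitz domains}, Duke Math. J. 57 (1988).

\bibitem{Galdi} G.~P. Galdi, \emph{An Introduction to the Mathematical Theory of the Navier--Stokes Equations: Steady-State Problems}, 2nd ed., Springer, 2011.

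\bibitem{GM} M.~Giaquinta and G.~Modica, \emph{Nonlinear systems of the type of the stationary Navier--Stokes system}, J. Reine Angew. Math. 330 (1982).

\bibitem{Guo10} Y.~Guo, \emph{Decay and continuity of the Boltzmann equation in bounded domains}, Arch. Ration. Mech. Anal. 197 (2010).

\bibitem{GW23} Y.~Guo and L.~Wu, \emph{$L^2$ diffusive expansion for neutron transport equation}, arXiv:2301.11996.

\bibitem{JK} D.~Jerison and C.~E. Kenig, \emph{The inhomogeneous Dirichlet problem in Lipschitz domains}, J. Funct. Anal. 130 (1995).

\bibitem{Med} R.~Medina, \emph{The Boltzmann equation with non-isothermal Maxwell boundary conditions}, arXiv:2604.13572.

\bibitem{MW} M.~Mitrea and M.~Wright, \emph{Boundary value problems for the Stokes system in arbitrary Lipschitz domains}, Ast\'erisque 344 (2012).

\bibitem{OW23} Z.~Ouyang and L.~Wu, \emph{Diffusive limit of the Boltzmann equation in bounded domains}, arXiv:2304.01129.

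\bibitem{OW26} Z.~Ouyang and L.~Wu, \emph{Kinetic wedge layers and diffusive limit of neutron transport in polygonal domains}, arXiv:2609.00698.

\bibitem{Shen95} Z.~Shen, \emph{A note on the Dirichlet problem for the Stokes system in Lipschitz domains}, Proc. Amer. Math. Soc. 123 (1995).

\bibitem{Shen17} Z.~Shen, \emph{Boundary estimates in elliptic homogenization}, Anal. PDE 10 (2017).

\bibitem{Sone} Y.~Sone, \emph{Molecular Gas Dynamics: Theory, Techniques, and Applications}, Birkh\"auser, 2007.

\bibitem{TA} S.~Taguchi and K.~Aoki, \emph{Rarefied gas flow around a sharp edge induced by a temperature field}, J. Fluid Mech. 694 (2012).

\bibitem{Ver} G.~Verchota, \emph{Layer potentials and regularity for the Dirichlet problem for Laplace's equation in Lipschitz domains}, J. Funct. Anal. 59 (1984).

\bibitem{WG15} L.~Wu and Y.~Guo, \emph{Geometric correction for diffusive expansion of steady neutron transport equation}, Comm. Math. Phys. 336 (2015).

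\bibitem{WO20} L.~Wu and Z.~Ouyang, \emph{Asymptotic analysis of Boltzmann equation in bounded domains}, arXiv:2008.10507.

\end{thebibliography}

\end{document}
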